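\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\Ab}{\mathcal{A}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sK}{\mathsf{K}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title{\bf Fisher information and uniform bounds for the space-homogeneous Boltzmann equation with screened Coulomb potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Fisher information is non-increasing along the homogeneous Boltzmann equation in $\R^3$ for the exact scattering kernels of a class of repulsive potentials containing those of Debye--Yukawa and Thomas--Fermi. For these two potentials, we deduce that large solutions are bounded on every finite interval of the Landau time scale, uniformly in the screening length.
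\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The velocity distribution $f=f(t,v)\ge0$ of a homogeneous gas in $\R^3$ obeys the Boltzmann equation
\begin{equation}\label{e:boltz}
\partial_t f=Q_B(f,f),\qquad Q_B(g,f)(v)=\iint_{\R^3\times S^2}(g'_*f'-g_*f)\,B(r,\theta)\dd\sigma\dd w .
\end{equation}
Here $g_*=g(w)$, $f'=f(v')$, $g'_*=g(w')$ and
\[ r=|v-w|,\qquad v'=\frac{v+w}2+\frac r2\sigma,\qquad w'=\frac{v+w}2-\frac r2\sigma,\qquad \cos\theta=\frac{v-w}{r}\cdot\sigma .\]
We consider initial data $\fin\ge0$ such that
\begin{equation}\label{e:data}
\int\fin=1,\qquad \int\fin|v|^2<\infty,\qquad I(\fin)<\infty,\qquad\text{where } I(f)=\int\frac{|\nabla f|^2}{f}\dd v
\end{equation}
is the Fisher information.

C.~Imbert, L.~Silvestre and C.~Villani \cite{ISV} found a condition on $B$ under which $I(f)$ decreases, and they checked it for hard spheres and inverse power laws. In these cases a scaling symmetry gives $B=r^\gamma b(\theta)$. The interaction of ions in a plasma is modelled by the Debye--Yukawa potential $e^{-\rho/\lambda}/\rho$, which has no such symmetry. Its kernel is neither explicit nor a product. To our knowledge, the monotonicity of $I(f)$ was open for it, as for every smooth potential other than a power law. We prove it here, and we use it to bound solutions independently of $\lambda$.

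\subsection{Potentials and solutions}

\paragraph{Admissible potentials.}
Let $D=\rho\,\mathrm d/\mathrm d\rho$. To a smooth potential $\phi\colon(0,\infty)\to(0,\infty)$ with $D\phi<0$ and $\phi(\infty)=0$ we associate
\[ \Gamma=-D\phi,\qquad q=-D\Gamma/\Gamma .\]
The function $q$ is a local exponent: it equals $k$ when $\phi=\rho^{-k}$.

\begin{defi}[Admissible potentials]
The potential $\phi$ is \emph{admissible} if $q\not\equiv1$ and
\[ q\ge1,\qquad 0\le Dq\le q+1 .\]
It is a \emph{screened Coulomb potential} if in addition $\rho\phi(\rho)\to1$ as $\rho\to0$ and $\int_0^\infty\rho\,\phi\dd\rho<\infty$.
\end{defi}

\begin{rem}
The three inequalities say that the force decays at least as fast as Coulomb's, is log-concave in $\log\rho$, and is log-convex in $\rho$. They do not depend on the units of length and energy. The powers $\rho^{-k}$ with $k>1$ are admissible, and so is $\rho^{-k}e^{-\rho}$ for $k\ge1$. The Debye--Yukawa and Thomas--Fermi potentials are screened Coulomb potentials, see Lemma~\ref{l:examples}.
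\end{rem}

\paragraph{The scattering kernel.}
We choose units in which the energy of the relative motion is $r^2$. An encounter with impact parameter $b$ produces the deflection
\[ \Theta(r,b)=\pi-2\int_{\rho_b}^\infty\frac{b\dd\rho}{\rho^2\sqrt{1-b^2/\rho^2-\phi(\rho)/r^2}},\]
where $\rho_b$ is the zero of the square root. The map $b\mapsto\Theta(r,b)$ is invertible (Lemma~\ref{l:abel}). Its inverse $b(r,\theta)$ defines the \emph{kernel of $\phi$},
\begin{equation}\label{e:B}
B(r,\theta)=\frac{r\,b\,|\partial_\theta b|}{\sin\theta},\qquad\text{so that}\qquad \int_{S^2}\psi(\theta)B\dd\sigma=2\pi r\int_0^\infty\psi(\Theta)\,b\dd b .
\end{equation}
No angular cut-off is made.

\begin{defi}[Solutions]
A solution of \eqref{e:boltz} on $[0,T]$ is \emph{regular} if it is positive, $C^1$ in time with values in the Schwartz class, and if the $v$-derivatives of $\log f$ up to order four grow at most polynomially, uniformly in time.
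A \emph{strong solution} is a non-negative $f\in L^\infty_{\rm loc}([0,\infty);W^{1,1}(\R^3))$ such that $f(t)=\fin+\int_0^tQ_B(f,f)$ in $L^1$.
\end{defi}

\subsection{Main results}

\begin{thm}[Monotonicity of the Fisher information]\label{t:main}
Let $B$ be the kernel of an admissible potential $\phi$.
\begin{itemize}
\item[(i)] The Fisher information of every regular solution of \eqref{e:boltz} is non-increasing in time.
\item[(ii)] Assume $\int_0^\infty\rho\,\phi\dd\rho<\infty$. For every $\fin$ satisfying \eqref{e:data} there is a unique global strong solution, and its Fisher information is non-increasing in time.
\end{itemize}
\end{thm}

In a plasma the screening length $\lambda$ is large. The kernel is then divided by the Coulomb logarithm $\log\lambda$, which is the normalisation of the Landau approximation \cite{AV}.

\begin{thm}[Uniform bound]\label{t:unif}
Let $\phi$ be a screened Coulomb potential, and let $B_\lambda$ be the kernel of $\phi_\lambda=\lambda^{-1}\phi(\cdot/\lambda)$. Let $\fin$ satisfy \eqref{e:data}, be bounded and have moments of every order. Then the strong solutions $f^\lambda$ associated with the kernels $B_\lambda/\log\lambda$ satisfy, for every $T>0$,
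\[ \sup_{\lambda\ge4}\|f^\lambda\|_{L^\infty((0,T)\times\R^3)}<\infty .\]
\end{thm}

\begin{rem}
Statement (i) is an a priori one: we construct solutions only under the assumption of (ii). Attractive forces, potentials of finite range and mixtures are not treated.
\end{rem}

Both theorems rest on the following property of classical scattering.

\begin{thm}[Dependence of the kernel on the speed]\label{t:scat}
The kernel of an admissible potential satisfies $|r\partial_rB|\le3B$ for all $r>0$ and $\theta\in(0,\pi)$.
\end{thm}

\begin{rem}
The constant is optimal, since $r\partial_rB/B=1-4/k$ for $\phi=\rho^{-k}$.
\end{rem}

To prove Theorem~\ref{t:scat}, we write $r\partial_r\Theta$ and $b\partial_b\Theta$ as Abel transforms of two explicit functions. The quotient of these functions is monotone precisely when $q$ is. This lets us transfer pointwise inequalities through the singular integral.

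The criterion of \cite[Theorem~1.5]{ISV} reads $|r\partial_rB|\le2\sqrt\Lambda\,B$, where $\Lambda$ is the constant of an inequality on the sphere. For an arbitrary angular dependence, that paper gives $\Lambda\ge1$ in dimension three, while we need $9/4$. We obtain this value one angle at a time, so that nothing has to be known about the shape of $B(r,\cdot)$.

Theorem~\ref{t:main} provides an $L^3$ bound that does not depend on $\lambda$. We turn it into Theorem~\ref{t:unif} by a De Giorgi iteration on convex truncations of $f$. The coercivity estimate we use saturates at frequency $\sqrt\lambda$, and we stop the iteration there. Screening makes the remaining scales harmless in the source term.

\subsection{Review of literature}

The decrease of the Fisher information was found by H.~McKean \cite{McK} for Kac's model. G.~Toscani \cite{Tos} and C.~Villani \cite{V98} extended it to Maxwell molecules. N.~Guillen and L.~Silvestre \cite{GS} proved it for the Landau equation with Coulomb interaction, by lifting the problem to $\R^6$.

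The work closest to ours is \cite{ISV}; see also the notes \cite{Vnotes}. The computation in Section~\ref{s:fisher} and the use of the curvature of the sphere in Proposition~\ref{p:sphere} come from there. The criterion of \cite{ISV} allows kernels that are not products, but the interactions for which it is verified there are hard spheres and power laws. For $\rho^{-k}$ with $k<4/3$ the verification is numerical.

For screened potentials, R.~Alexandre and C.~Villani \cite{AV} justified the Landau approximation in a class of weak solutions. The regularity results we know of replace the kernel by a model. Y.~Morimoto, S.~Ukai, C.-J.~Xu and T.~Yang \cite{MUXY} use a kernel with a logarithmic angular singularity. L.~He and X.~Yang \cite{HY} use Rutherford's kernel with an angular cut-off, and obtain uniform estimates for short times.

The Abel representation of $\Theta$ goes back to O.~Firsov \cite{Fir}. The condition $q\ge1$ is used in \cite{GST} to make $\Theta$ monotone in $b$. Our uniqueness proof follows the $W^{1,1}$ approach of L.~Desvillettes and C.~Mouhot \cite{DM}. We handle convex truncations through the Bregman identity of F.~Golse, C.~Imbert and L.~Silvestre \cite{GIS}.

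\paragraph{Organisation of the article.}
Section~\ref{s:prelim} collects basic facts about potentials and collision operators. Theorem~\ref{t:scat} is proved in Section~\ref{s:scat} and the inequality on the sphere in Section~\ref{s:sphere}. Section~\ref{s:fisher} gives Theorem~\ref{t:main}(i), and Section~\ref{s:unif} gives Theorem~\ref{t:unif}. Theorem~\ref{t:main}(ii) is proved in Appendix~\ref{s:construction}.

\paragraph{Notation.}
Primes refer to post-collisional values. A dot denotes the derivative of a function of one variable. We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$ and $x_+=\max(x,0)$. Positive constants $c,C$ may change from line to line.

\section{Preliminaries}\label{s:prelim}

\subsection{About admissible potentials}

Set $p=\Gamma/\phi=-D\log\phi$ and $a=p-q$. Then $Dp=ap$.

\begin{lem}[Comparison of exponents]\label{l:pq}
If $q$ is positive and non-decreasing, then $a\ge0$. If $\phi$ is admissible, then $0\le a\le\min(1,p-1)$.
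\end{lem}
\begin{proof}
For $s\ge\rho$ we have $\Gamma(s)\le\Gamma(\rho)(s/\rho)^{-q(\rho)}$. Integrating against $\mathrm ds/s$ gives $\phi\le\Gamma/q$, that is $p\ge q$. If $Dq\le q+1$, then $-\ddot\phi/\dot\phi=(q+1)/\rho$ is non-increasing. Hence $|\dot\phi(s)|\ge|\dot\phi(\rho)|e^{-(q(\rho)+1)(s-\rho)/\rho}$, and $\phi\ge\Gamma/(q+1)$. Finally $a\le p-1$ because $q\ge1$.
\end{proof}

The Thomas--Fermi potential is the positive decreasing radial solution of $\Delta\phi=\phi^{3/2}$ in $\R^3\setminus\{0\}$ such that $\rho\phi\to1$ at the origin and $\phi\to0$ at infinity.

\begin{lem}[Examples]\label{l:examples}
The potentials $\rho^{-k}e^{-\rho}$, $k\ge1$, are admissible. The potential $e^{-\rho}/\rho$ and the Thomas--Fermi potential are screened Coulomb potentials.
\end{lem}
\begin{proof}
For $\rho^{-k}e^{-\rho}$ we find $q=k+\rho-\frac\rho{k+\rho}\ge\max(1,\rho)$ and $Dq=\rho\big(1-\frac k{(k+\rho)^2}\big)\in[0,\rho]$.

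The Thomas--Fermi equation reads $p(q-1)=\rho^2\phi^{1/2}$. Thus $q>1$ and
\[ Dq=(q-1)E,\qquad E=2-\tfrac p2-a=2+q-\tfrac32p .\]
For $\ell>1$, the function $\ell^4\phi(\ell\,\cdot)$ solves the same equation and exceeds $\phi$ near the origin. By the maximum principle it is everywhere at least $\phi$, whence $p\le4$.

Wherever $E<0$ we have $a\ge-E>0$, so that $DE=Dq-\frac32ap<0$. If $E$ were negative at some point, $a$ would therefore stay above a positive constant from there on, and $p$ would be unbounded. Hence $Dq\ge0$. Lemma~\ref{l:pq} then gives $p\ge q$, so $Dq\le(q-1)(2-q/2)\le9/8$. Finally $\rho^2\phi^{1/2}=p(q-1)\le12$, which makes $\rho\phi$ integrable.
\end{proof}

\subsection{Collision operator}

Replacing $B$ with $(B(r,\theta)+B(r,\pi-\theta))\un_{\theta\le\pi/2}$ does not change $Q_B(f,f)$. It preserves the inequality $|r\partial_rB|\le3B$, and it does not increase $\int\theta B\dd\sigma$ or $\int\theta^2B\dd\sigma$. Outside Section~\ref{s:scat}, kernels are symmetrised in this way. They are all locally Lipschitz in $r$.

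For $\psi\in C^2$, Taylor's formula and an integration over the azimuth give the classical bound
\begin{equation}\label{e:taylor}
\Big|\int A\,(\psi'+\psi'_*-\psi-\psi_*)\dd\sigma\Big|\le Cr^2\sup_{|x|\le|v|+|w|}|\nabla^2\psi(x)|\int\theta^2A\dd\sigma .
\end{equation}

\begin{lem}[Cancellation lemma -- {\cite[Lemma~1]{ADVW}}]
For a kernel $A$ supported in $\{\theta\le\pi/2\}$, we have $\iint A\,(g'_*-g_*)\dd\sigma\dd w=S_A*g$, with the radial function
\[ S_A(r)=\int_{S^2}\Big[\frac1{\cos^3(\theta/2)}A\Big(\frac r{\cos(\theta/2)},\theta\Big)-A(r,\theta)\Big]\dd\sigma .\]
\end{lem}

Consequently,
\begin{gather}
Q_A(g,f)=\iint A\,g'_*(f'-f)\dd\sigma\dd w+f\,(S_A*g),\label{e:split}\\
S_A(r)=\int_{S^2}\int_{\cos(\theta/2)}^1\tau^{-4}(3A+r\partial_rA)(r/\tau,\theta)\dd\tau\dd\sigma .\label{e:S}
\end{gather}
For a kernel $A$ of any sign, let
\[ \kappa_A(r)=\sup_{r\le s\le\sqrt2r}\ s\int\theta\,\big(|A|+s|\partial_sA|\big)(s,\theta)\dd\sigma .\]

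\begin{lem}[An $L^1$ estimate]\label{l:L1}
If $\kappa_A$ is bounded, both terms of \eqref{e:split} converge absolutely in $L^1$ for $g\in L^1$, $f\in W^{1,1}$, and
\[ \|Q_A(g,f)\|_1\le C\iint\kappa_A(r)|g_*|\Big(|\nabla f|+\frac{|f|}r\Big)\dd v\dd w\le C\|\kappa_A\|_\infty\|g\|_1\|\nabla f\|_1 .\]
\end{lem}
\begin{proof}
In \eqref{e:S} we have $\theta\ge2\arccos\tau$, and $1/\arccos\tau$ is integrable on $[2^{-1/2},1]$. Hence $|S_A|\le C\kappa_A/r$.

By the pre-post collisional change of variables, the first term of \eqref{e:split} has norm at most $\iiint|A||g_*||f'-f|$. Fix $w$ and take it as the origin. Then $v=re$ and $v'=r\cos(\theta/2)e'$, where the unit vectors $e,e'$ make the angle $\theta/2$, and the measure on pairs $(e,e')$ is invariant under rotations. Join $v$ to $re'$ by an arc, and $re'$ to $v'$ by a segment. If $G(r)$ is the average of $|\nabla f|$ on the sphere of radius $r$, the average of $|f'-f|$ is at most
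\[ \frac{r\theta}2G(r)+\int_{\cos(\theta/2)}^1r\,G(\tau r)\dd\tau .\]
The first part is as required. In the second we substitute $r/\tau$ for $r$ and argue as for $S_A$. The last inequality of the lemma follows from Hardy's inequality $\int|f|/r\dd v\le\frac12\|\nabla f\|_1$.
\end{proof}

In this situation $Q_A(g,f)$ is the $L^1$ limit of its angular cut-offs. For bounded Lipschitz $\psi$ it follows that
\begin{equation}\label{e:weak}
\int Q_A(g,f)\,\psi=\iiint A\,g_*f\,(\psi'-\psi).
\end{equation}

\begin{lem}[Bregman identity -- {\cite[Section~1.1]{GIS}}]\label{l:breg}
Let $A,g,f$ be as in Lemma~\ref{l:L1}. Let $\varphi$ be convex and Lipschitz with $\varphi(0)=0$, and let $d_\varphi(x,y)=\varphi(y)-\varphi(x)-\dot\varphi(x)(y-x)\ge0$. Then
\[ \int\dot\varphi(f)\,Q_A(g,f)=-\iiint A\,g'_*\,d_\varphi(f,f')+\int\big(f\dot\varphi(f)-\varphi(f)\big)(S_A*g).\]
\end{lem}
\begin{proof}
Subtract $\int Q_A(g,\varphi(f))=0$ from the left-hand side and apply \eqref{e:split} to both terms.
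\end{proof}

\subsection{Functional inequalities}

\begin{thm}[Coercivity -- {\cite[Sections~5 and~6]{ADVW}}]\label{t:advw}
Let $A_0(\theta)\ge0$ be supported in $[0,\pi/2]$, and let $g\ge0$ have mass at least $1/2$. For $u\in L^2$,
\[ \iiint A_0\,g_*(u'-u)^2\ge c\int|\hat u(\xi)|^2\int A_0\min(1,|\xi|^2\theta^2)\dd\sigma\dd\xi,\]
where $c>0$ depends only on an upper bound for $\int g\,(1+|v|+\log(1+g))$.
\end{thm}

Brackets $\av{\cdot}$ denote the mean of a periodic function.

\begin{thm}[Sobolev inequality with exponent $-2$ -- {\cite{EHL}, \cite[(9)]{DELL}}]\label{t:ehl}
Every positive $\pi$-periodic $\zeta\in H^1_{\rm loc}(\R)$ satisfies $\av{\zeta^2}-\av{\zeta^{-2}}^{-1}\le\langle\dot\zeta^2\rangle$.
\end{thm}

\section{Scattering estimates}\label{s:scat}

In this section $\phi$ is admissible. Fix $r>0$. Since $p\ge1$, there is a unique $\rho_0$ with $\phi(\rho_0)=r^2$. We write $p_0,a_0$ for the values of $p,a$ at $\rho_0$. Integrating $Dp\le p=-D\log\phi$ gives
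\begin{equation}\label{e:pgrowth}
p\le p_0+\log(r^2/\phi)\qquad\text{for }\rho\ge\rho_0 .
\end{equation}

\subsection{Pointwise inequalities}

For $\rho>\rho_0$, define
\[ \omega=\log\rho+\tfrac12\log\Big(1-\frac\phi{r^2}\Big),\qquad m=\frac{p\,\phi}{2(r^2-\phi)},\qquad h=\frac m{1+m}\in(0,1).\]
We have $D\omega=1+m$, so $\rho\mapsto\omega$ is a diffeomorphism onto $\R$. We regard all quantities as functions of $(r,\omega)$, and the dot stands for $\partial_\omega=(1-h)D$. Let
\[ \chi=q(1-h)+2h,\quad n=\frac2p\Big(1+\frac a\chi\Big),\quad P=h(1-h)\chi,\quad N=nP,\quad J=(3h-1)\chi+1-2h .\]
Lemma~\ref{l:pq} gives $2+a\le2p$, and so
\begin{equation}\label{e:basic}
\chi\ge1+h,\qquad n\ge\frac2p,\qquad n\chi=2(1-h)+2h\,\frac{2+a}p\le2(1+h).
\end{equation}

\begin{lem}[Differential identities]\label{l:ident}
We have $\dot h=-P$ and $r\partial_rh=-N$. The function $n$ is non-increasing in $\omega$, and its limit $n_0$ at $-\infty$ satisfies $n_0\le\min(2,3/p_0)$. Moreover,
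\[ \frac{\dot P}P=J-1+e_1,\qquad\frac{\dot N}P=n(J-1)-e_2,\]
with $0\le e_1\le2(1-h)$ and $0\le e_2\le\min(4h,0.7)$.
\end{lem}
\begin{proof}
From $Dm=-m(q+2m)$ we get $\dot h=-P$. Differentiating the definition of $\omega$ at fixed $\omega$ gives $r\partial_r\log\rho=-2h/p$. Since $h=1-\partial_\omega\log\rho$ and $\dot p=(1-h)ap$, we obtain $r\partial_rh=\partial_\omega(2h/p)=-N$. Next,
\[ \dot a=(1-h)(ap-Dq),\qquad\dot\chi=(1-h)^2Dq+(q-2)P .\]
Therefore
\[ \frac p2\dot n=\frac{(1-h)a}\chi\big[p-a-\chi-(q-2)h\big]-\frac{(1-h)\big(\chi+a(1-h)\big)}{\chi^2}Dq .\]
The square bracket vanishes, so $\dot n\le0$. As $\omega\to-\infty$ we have $h\to1$, whence $n_0=(2+a_0)/p_0$.

Using $(q-2)(1-h)=\chi-2$ and $\dot N=\dot nP+n\dot P$, we find the last two identities with
\[ e_1=\frac{(1-h)^2Dq}\chi,\qquad e_2=\frac{2h(1-h)Dq}{p\chi}.\]
As $Dq\le2q\le2p$ and $q(1-h)\le\chi$, we get $e_1\le2(1-h)$ and $e_2\le\frac{4h(1-h)}{1+h}\le4(3-2\sqrt2)<0.7$.
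\end{proof}

\begin{lem}[Two pointwise bounds]\label{l:pointwise}
We have
\[ n_0(\dot P-P)_+\le2P\qquad\text{and}\qquad n_0(\dot P-P)_+\le\dot N+N+2P .\]
\end{lem}
\begin{proof}
Let $\delta=J-2h$. By Lemma~\ref{l:ident}, $\dot P-P\le\delta P$. It suffices to show that
\[ n_0\delta_+\le2\qquad\text{and}\qquad n_0\delta_+\le nJ+2-e_2 .\]

\emph{The case $h\le1/3$.} Since $\chi\ge1$, we have $\delta\le-h<0$. By \eqref{e:basic},
\[ nJ+2\ge2-2(1-3h)(1+h)\ge4h\ge e_2 .\]

\emph{The case $h>1/3$.} Now $J\ge h>0$, so we may assume $\delta>0$. We have
\[ \delta=1+(q-3)(3h-1)(1-h)-3(1-h)^2\le\max(1,p/3),\]
because $0\le(3h-1)(1-h)\le1/3$. Note also that $n_0\delta-nJ=(n_0-n)\delta-2hn$.

If $p\le3$, then $n_0\delta\le2$ and $n\ge2/3$, so $n_0\delta-nJ\le\frac43-\frac49<1.3$.

If $p>3$, we use $m>1/2$, which means $r^2/\phi<1+p$. By \eqref{e:pgrowth}, $p_0\ge p-\log(1+p)\ge0.53\,p$. Hence $n_0\delta\le p/p_0\le1.9$ and $n_0\delta-nJ\le(n_0-\frac2p)\frac p3\le1.9-\frac23<1.3$.

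We conclude with $e_2\le0.7$.
\end{proof}

\subsection{The deflection angle}

Let $\beta=\log b$. For a bounded function $\psi$ of $\omega$, set
\[ \Ab\psi(\beta)=\int_0^\infty\psi(\beta+\tau)k(\tau)\dd\tau,\qquad k(\tau)=\frac2{\sqrt{e^{2\tau}-1}} .\]
We have $\int_0^\infty k=\pi$ and $-\dot k\ge k$.

\begin{lem}[Abel representation]\label{l:abel}
We have $\Theta=\Ab h$, $\partial_\beta\Theta=-\Ab P$ and $r\partial_r\Theta=-\Ab N$. The map $b\mapsto\Theta$ is a decreasing diffeomorphism from $(0,\infty)$ onto $(0,\pi)$, and
\begin{equation}\label{e:born}
\Theta(r,b)\le\pi\,\Gamma(b)/r^2 .
\end{equation}
\end{lem}
\begin{proof}
Since $\mathrm d\rho/\rho=(1-h)\dd\omega$, the definition of $\Theta$ becomes
\[ \Theta=\pi-\int_\beta^\infty\frac{2b\,(1-h)\dd\omega}{\sqrt{e^{2\omega}-b^2}}=\Ab h .\]
The functions $P,N,\dot P,\dot N$ are $O(p^2h)$. By \eqref{e:pgrowth} and $h\le\min(1,m)$, the quantity $p^2h$ is bounded, locally uniformly in $r$, and tends to $0$ as $\omega\to+\infty$. We may thus differentiate under the integral sign, here and in the next proof. The diffeomorphism property follows from $P>0$, $h(-\infty)=1$ and $h(+\infty)=0$.

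By \eqref{e:basic}, $N\le2h$. Hence $r^2\Theta$ is non-decreasing in $r$, and it suffices to prove \eqref{e:born} when $r^2\ge2\phi(b)$. In that case $\omega\ge\beta$ implies $\rho\ge b$, and so $h\le m\le\Gamma(b)/r^2$.
\end{proof}

As $q$ is non-decreasing and $q\not\equiv1$, we have $\Gamma(b)=O(b^{-q_1})$ at infinity for some $q_1>1$. Then \eqref{e:B} and \eqref{e:born} give
\begin{equation}\label{e:moments}
\int\theta^2B\dd\sigma<\infty,\qquad r\int\theta B\dd\sigma\le K_\phi:=4\pi^2\int_0^\infty\rho\,\phi\dd\rho .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:scat}]
Let $\nu=\Ab N/\Ab P$, and let $\dot\nu$ be its derivative in $\beta$. Since $n$ is non-increasing, $0<\nu(\beta)\le n(\beta)\le n_0\le2$.

The inverse function $\beta(r,\theta)$ satisfies $r\partial_r\beta=-\nu$. Differentiating in $\theta$ gives $r\partial_r\log|\partial_\theta\beta|=-\dot\nu$. As $B=re^{2\beta}|\partial_\theta\beta|/\sin\theta$, we get
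\[ \frac{r\partial_rB}B=1-2\nu-\dot\nu .\]
We have to show that $-2\le2\nu+\dot\nu\le4$. Set
\[ X=\frac{\Ab(\dot P-P)}{\Ab P},\qquad Y=\frac{\Ab(\dot N-N)}{\Ab P},\qquad\text{so that}\qquad\dot\nu=Y-\nu X .\]
Lemma~\ref{l:pointwise} gives $n_0X_+\le2$ and $n_0X_+\le Y+2\nu+2$. Since $\nu X\le n_0X_+$, the second inequality yields the lower bound.

For the upper bound, fix $\beta$ and consider $R=n(\beta)P-N$. This function is non-negative on $[\beta,\infty)$ and vanishes at $\beta$. An integration by parts therefore has no boundary term, and
\[ \Ab\dot R(\beta)=\int_0^\infty R(\beta+\tau)(-\dot k(\tau))\dd\tau\ge\Ab R(\beta).\]
This says that $Y\le n(\beta)X$. It follows that
\[ \dot\nu\le(n(\beta)-\nu)X\le(n_0-\nu)\frac2{n_0}\le2-\nu,\]
and $2\nu+\dot\nu\le2+\nu\le4$.
\end{proof}

\section{An inequality on the sphere}\label{s:sphere}

\subsection{Periodic functions}

\begin{lem}[A trigonometric inequality]\label{l:trig}
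Let $\theta\in(0,\pi/2)$ with $\cos\theta\ge0.64$, and let $k\ge1$ be an integer. Set $\sS=\sin k\theta$, $\sC=\cos k\theta$ and $\sK=k\sin\theta$. Then
\[ H_k:=\big(\tfrac43\sK^2-\tfrac94\big)\sS^2+2.1\,\sK\sS\sC+\tfrac38\sK^2\sC^2\ge0 .\]
\end{lem}
\begin{proof}
\emph{The case $k\theta\le\pi/2$.} Here $\sK\ge\sS>0$ and $\sC\ge0$, so
\[ H_k/\sS^2\ge\tfrac43\sK^2-\tfrac94+2.1\,\sC+\tfrac38\sC^2 .\]
If $\sC\ge0.64$, we use $\sK^2\ge1-\sC^2$. This gives the concave function $-\frac{11}{12}+2.1\,\sC-\frac{23}{24}\sC^2$, which is positive at $0.64$ and at $1$. If $\sC<0.64$, then $k\ge2$ and $\sK\ge2\sin(k\theta/2)$. Thus $\sK^2\ge2(1-\sC)$, which gives the lower bound $\frac5{12}-\frac{17}{30}\sC>0$.

\emph{The case $k\theta>\pi/2$.} If $\sK\ge2$, then $H_k$ is a positive quadratic form in $(\sS,\sK\sC)$, because $4(\frac{16}3-\frac94)\frac38>2.1^2$. Let $\sK<2$. In our range $\sin\theta\ge\frac78\theta$, so $k\theta<\frac{16}7<\frac{3\pi}4$. Hence $y=-\sC/\sS\in(0,1)$ and
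\[ \sK\ge\tfrac78\big(\tfrac\pi2+\arctan y\big)\ge\tfrac{7\pi}{32}(2+y)\ge0.687\,(2+y).\]
The expression $H_k/\sS^2=\frac43\sK^2-\frac94-2.1\,\sK y+\frac38\sK^2y^2$ increases with $\sK\ge1$. Substituting the lower bound,
\[ H_k/\sS^2\ge0.26-0.37y-0.11y^2+0.7y^3\ge0.26-0.48y+0.7y^3 .\]
The last polynomial is positive on $[0,\frac12]$ and increasing on $[\frac12,1]$.
\end{proof}

\begin{lem}[Inequality on the circle]\label{l:circle}
Let $F=e^U\in H^1_{\rm loc}(\R)$ be positive and $\pi$-periodic, and let $\theta\in(0,\pi/2]$. Let primes denote translation by $\theta$, and set $\bar F=\frac{F+F'}2$ and $T=\frac{F'-F}{F'+F}$. Then
\[ \mathcal G:=\av{\bar F(\dot U'-\dot U)^2}+\sin^2\theta\av{F\dot U^2}\ge9\av{\bar FT^2}.\]
\end{lem}
\begin{proof}
Let $\psi=\sqrt F$, $\eta=\psi'-\psi$, $\zeta=\psi'+\psi$ and $x=\eta/\zeta\in(-1,1)$. Let $e=\zeta\dot x=\dot\eta-x\dot\zeta$. Direct computations give $4\bar F=\eta^2+\zeta^2$ and
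\[ \bar FT^2=\frac{\eta^2}{1+x^2},\qquad\bar F(\dot U'-\dot U)^2=\frac{4\bar F\dot T^2}{(1-T^2)^2}=\frac{4(1+x^2)}{(1-x^2)^2}e^2,\qquad\av{F\dot U^2}=\av{\dot\eta^2+\dot\zeta^2}.\]

\paragraph{Large angles.} Assume $\cos\theta\le0.64$, so that $\sin^2\theta\ge0.59$. Let $\alpha=\bar F^{1/2}$ and $z=\alpha T$. We have $4\dot\alpha^2\le\dot\eta^2+\dot\zeta^2$. Since $T^2+(1-T^2)^2\le1$, the Cauchy--Schwarz inequality gives $\dot z^2\le\dot\alpha^2+\alpha^2\dot T^2/(1-T^2)^2$. By Wirtinger's inequality,
\[ \mathcal G\ge4\sin^2\theta\av{\dot z^2}\ge16\sin^2\theta\,\big(\av{z^2}-\av z^2\big).\]
The function $\eta=z\sqrt{1+x^2}$ has mean zero, and $\big|z-\frac2{1+\sqrt2}\eta\big|\le(3-2\sqrt2)|z|$. Thus $\av z^2\le0.03\av{z^2}$. We conclude because $16\times0.59\times0.97>9$.

\paragraph{Small angles.} Assume $\cos\theta\ge0.64$, so that $\sin^2\theta\le0.6$. The Cauchy--Schwarz inequality gives $\dot\eta^2-\dot\zeta^2\le e^2/(1-x^2)$. Hence
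\[ \mathcal G\ge3.8\av{e^2}+\sin^2\theta\av{\tfrac43\dot\eta^2+\tfrac23\dot\zeta^2}.\]
Let $c_0=\av{\zeta^{-2}}^{-1}$. As $\av{e/\zeta}=\av{\dot x}=0$, we have
\[ 2\av{\eta\dot\zeta}=-\av{\zeta^2\dot x}=-\av{e\,(\zeta-c_0/\zeta)}.\]
Theorem~\ref{t:ehl} gives $\av{(\zeta-c_0/\zeta)^2}=\av{\zeta^2}-c_0\le\langle\dot\zeta^2\rangle$. Since $2.1^2/(4\times3.8)\le\frac7{24}$, Young's inequality yields
\[ 4.2\sin\theta\av{\eta\dot\zeta}\le3.8\av{e^2}+\tfrac7{24}\sin^2\theta\av{\dot\zeta^2}.\]
Writing $\psi(s)=\sum\psi_ke^{2iks}$, we arrive at
\[ \mathcal G-9\av{\eta^2}\ge\av{\tfrac43\sin^2\theta\,\dot\eta^2+4.2\sin\theta\,\eta\dot\zeta+\tfrac38\sin^2\theta\,\dot\zeta^2-9\eta^2}=32\sum_{k\ge1}H_k|\psi_k|^2 .\]
This is non-negative by Lemma~\ref{l:trig}, and $\eta^2\ge\bar FT^2$.
\end{proof}

\subsection{Even functions on the sphere}

Let $\mathcal R=\sigma\times\nabla_\sigma$ be the vector of the generators of rotations.

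\begin{prop}[Inequality on the sphere]\label{p:sphere}
Let $F=e^U$ be even on $S^2$ and bounded below by a positive constant, with $\sqrt F\in H^1(S^2)$. Let $\mathbb E$ be the average over all pairs $(\sigma,\sigma')$ making a given angle $\theta\in(0,\pi/2]$. With $F'=F(\sigma')$, and $\bar F,T$ as above,
\[ \mathbb E\big[\bar F\,|(\mathcal RU)'-\mathcal RU|^2\big]\ge9\,\mathbb E\big[\bar FT^2\big].\]
\end{prop}
\begin{proof}
Write $\sigma=\sigma(s)$ and $\sigma'=\sigma(s+\theta)$, where $\sigma(s)=e_1\cos s+e_2\sin s$. Then $\mathbb E$ is the average over $s$ and over direct orthonormal frames $(e_1,e_2,e_3)$. Let $\dot U$ and $U_3$ be the derivatives of $U$ along $\dot\sigma$ and $e_3$. We have $\mathcal RU=\dot Ue_3-U_3\dot\sigma$. The vectors $\dot\sigma$ and $\dot\sigma'$ make the angle $\theta$, so
\[ |(\mathcal RU)'-\mathcal RU|^2\ge(\dot U'-\dot U)^2+\sin^2\theta\,\max\big(U_3^2,U_3'^2\big).\]
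Moreover $\mathbb E[\bar F\max(U_3^2,U_3'^2)]\ge\mathbb E[FU_3^2]=\mathbb E[F\dot U^2]$ by rotation invariance. It remains to apply Lemma~\ref{l:circle} on almost every great circle.
\end{proof}

\section{Monotonicity of the Fisher information}\label{s:fisher}

\subsection{Cut-off kernels}

We say that $A\ge0$ is a \emph{cut-off kernel} if $\int A\dd\sigma\le\mu$ and $|\partial_rA|\le\min(\mu,3/r)A$ for some constant $\mu$. We use the coordinates $y=\frac{v+w}2$ and $v-w=r\sigma$ in $\R^6$, and we set
\[ LF(y,r,\sigma)=\int_{S^2}A\,\big(F(y,r,\sigma')-F(y,r,\sigma)\big)\dd\sigma' .\]
Then $Q_A(f,f)=\int LF\dd w$ for $F=f\otimes f$.

Let $f$ be a probability density. The operator $L+\mu$ is positive, multiplies masses by $\mu$, and commutes with $\nabla_v+\nabla_w$. The Cauchy--Schwarz inequality thus gives
\begin{equation}\label{e:gain}
I\big(Q_A(f,f)+\mu f\big)\le\mu\iint\frac{|\nabla_vF+\nabla_wF|^2}F=2\mu I(f).
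\end{equation}
For the same reason, the gain term $Q^+$ of $Q=Q_A(f,f)$ satisfies $I(Q^+)\le2\mu I(f)$.

\begin{lem}[Sign of the dissipation]\label{l:sign}
Let $A$ be a cut-off kernel. Let $f$ be a probability density with $I(f)<\infty$, locally bounded below by positive constants, and let $\xi=\nabla\log f$. Then
\[ \int\big(2\xi\cdot\nabla Q-|\xi|^2Q\big)\dd v\in[-\infty,0].\]
The positive part of the integrand has integral at most $C_\mu(1+I(f))$.
\end{lem}
\begin{proof}
The loss term is $f$ times a bounded Lipschitz function. For the gain term,
\[ 2\xi\cdot\nabla Q^+-|\xi|^2Q^+\le2|\nabla Q^+|^2/Q^+-\tfrac12|\xi|^2Q^+ .\]
This proves the last assertion, and it allows us to assume $\int|\xi|^2Q^+<\infty$. All the integrals below then converge absolutely. With $U=\log F$, twice the quantity to be estimated equals
\[ \iint\big(2\nabla U\cdot\nabla LF-|\nabla U|^2LF\big)\dd v\dd w,\qquad|\nabla U|^2=\tfrac12|\nabla_yU|^2+2(\partial_rU)^2+\frac2{r^2}|\mathcal RU|^2 .\]
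Let $Z$ be a component of $\nabla_y$ or of $\mathcal R$, and let $u=ZU$. Since $Z$ commutes with $L$, exchanging $\sigma$ and $\sigma'$ gives, on each sphere,
\[ \int\big(2u\,ZLF-u^2LF\big)\dd\sigma=-\iint A\,\bar F\,(u'-u)^2\dd\sigma\dd\sigma' .\]
For $Z=\partial_r$, the right-hand side contains the additional term
\[ \iint\partial_rA\,(u-u')(F'-F)\le\iint A\,\bar F\Big((u'-u)^2+\frac9{r^2}T^2\Big).\]
The total contribution of the sphere is therefore at most
\[ \frac2{r^2}\iint A\,\bar F\,\Big(9T^2-|(\mathcal RU)'-\mathcal RU|^2\Big)\dd\sigma\dd\sigma' .\]
As $f\otimes f$ is even in $\sigma$, this is non-positive by Proposition~\ref{p:sphere}.
\end{proof}

\begin{lem}[Solutions with cut-off]\label{l:cutoff}
For a cut-off kernel and $\fin$ satisfying \eqref{e:data}, there is a global solution $f\in C^1([0,\infty);W^{1,1})$. It is non-negative, conserves mass and energy, and satisfies $I(f(t))\le I(\fin)$.
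\end{lem}
\begin{proof}
Existence, conservation laws and continuous dependence in $L^1$ are classical. The solution is the limit of the iteration
\[ f^0=\fin,\qquad f^{k+1}(t)=e^{-\mu t}\fin+\int_0^te^{-\mu(t-s)}\big(Q_A(f^k,f^k)+\mu f^k\big)(s)\dd s .\]
The functional $I$ is convex, $1$-homogeneous and lower semi-continuous. By \eqref{e:gain} and induction, $I(f(t))\le e^{\mu t}I(\fin)$. The regularity in $W^{1,1}$ follows from $\nabla Q_A(f,f)=Q_A(\nabla f,f)+Q_A(f,\nabla f)$.

Assume first that $\fin$ is above a positive multiple of a Gaussian $\mathcal M$. So is $f(t)\ge e^{-\mu t}\fin$. For almost every $v$, the function $t\mapsto|\nabla f|^2/f$ is absolutely continuous, with derivative $2\xi\cdot\nabla Q-|\xi|^2Q$. Lemma~\ref{l:sign} and Tonelli's theorem give $I(f(t))\le I(\fin)$. In general, apply this to $(1-\varepsilon)\fin+\varepsilon\mathcal M$ and let $\varepsilon\to0$.
\end{proof}

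\subsection{Regular solutions}

Let $B$ be the kernel of an admissible potential. For $j\ge1$, define
\begin{equation}\label{e:Bj}
A_j(r,\theta)=\un_{\theta\ge1/j}\,\min(1,j/r)\,B(r_j,\theta),\qquad r_j=\min(j,\max(r,1/j)).
\end{equation}
By Theorem~\ref{t:scat} and \eqref{e:moments}, these are cut-off kernels. They converge pointwise to $B$, and they are bounded by $\max(r^3,r^{-3})B(1,\theta)$.

\begin{proof}[Proof of Theorem~\ref{t:main}(i)]
For a regular solution, $\frac{\mathrm d}{\mathrm dt}I(f)=\int\psi\,Q_B(f,f)$ with $\psi=-2\Delta\log f-|\nabla\log f|^2$. Lemma~\ref{l:sign} and an integration by parts give
\[ \frac12\iiint A_j\,ff_*\,(\psi'+\psi'_*-\psi-\psi_*)=\int\psi\,Q_{A_j}(f,f)\le0 .\]
By \eqref{e:taylor}, the integral in $\sigma$ is bounded by $ff_*/r$ times a polynomial, uniformly in $j$. We let $j\to\infty$ by dominated convergence.
\end{proof}

\section{A bound that is uniform in the screening length}\label{s:unif}

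We work under the assumptions of Theorem~\ref{t:unif}. We write $A=B_\lambda/\log\lambda$ and $f=f^\lambda$, and we consider times $t\le T$. Constants may depend on $\phi$, $\fin$ and $T$, but not on $\lambda$. The potential $\phi_\lambda$ is admissible, so $|r\partial_rA|\le3A$, and Theorem~\ref{t:main}(ii) applies after a change of time scale. By Sobolev's inequality,
\begin{equation}\label{e:L3}
\|f(t)\|_3\le C .
\end{equation}

\subsection{Kernel and moment estimates}

\begin{lem}[Uniform kernel estimates]\label{l:kernel}
For all $r,\Xi>0$,
\begin{equation}\label{e:kernel}
\int\theta^2A\dd\sigma\le C\,\frac{1+(\log r)_+}{r^3},\qquad\int A(1,\theta)\min(1,\Xi^2\theta^2)\dd\sigma\ge c\min(\Xi^2,\lambda).
\end{equation}
Moreover, for every level $\ell\ge0$,
\begin{equation}\label{e:source}
0\le S_A*f\le C\big(1+\ell+\lambda\|(f-\ell)_+\|_2\big).
\end{equation}
\end{lem}
\begin{proof}
The functions $\rho\phi$ and $\rho\Gamma$ are non-increasing. Both tend to $1$ at the origin, the second one by l'H\^opital's rule. Thus $\phi_\lambda\le1/\rho$ and $\Gamma_\lambda:=-D\phi_\lambda\le1/\rho$. By \eqref{e:born},
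\[ \int_0^\infty\Theta^2b\dd b\le\frac{\pi^2}{r^4}\Big(\frac12+(\log\lambda r^2)_++\int_1^\infty\Gamma^2b\dd b\Big),\]
which gives the first estimate.

Take now $r=1$ and $\sqrt\lambda\le b\le\lambda$. For $\omega\in[\beta,\beta+1]$ we have $\rho\ge b\ge2$. Hence $\phi_\lambda\le\frac12$ and $\rho\le\sqrt2e^\omega\le4b$. It follows that $2m\ge\phi_\lambda(4b)\ge\phi(4)/b$. By Lemma~\ref{l:abel}, $c/b\le\Theta\le\pi/b\le\pi/2$. The second integral in \eqref{e:kernel} is then at least
\[ \frac c{\log\lambda}\int_{\sqrt\lambda}^\lambda\min(1,\Xi^2/b^2)\,b\dd b\ge\frac c2\min(\Xi^2,\lambda).\]

Theorem~\ref{t:scat} and \eqref{e:S} give $0\le S_A\le C\int\theta^2A\dd\sigma$. So $S_A\le C$ for $r\ge1$, and $S_A\le C\lambda/r$ everywhere by \eqref{e:moments}. A change of variables in the definition of $S_A$ also gives
\[ \int_0^1S_A\,r^2\dd r\le\int_{S^2}\int_1^{1/\cos(\theta/2)}A\,r^2\dd r\dd\sigma\le C .\]
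On the unit ball, $S_A$ thus has $L^1$ norm at most $C$ and $L^2$ norm at most $C\lambda$. Writing $f\le\ell+(f-\ell)_+$, we obtain \eqref{e:source}.
\end{proof}

\begin{lem}[Tails]\label{l:tails}
For every $k>0$ and $R\ge1$, we have $\int_{|v|>R}(f+f^2)\le C_kR^{-k}$.
\end{lem}
\begin{proof}
Let $\psi=\big(\varepsilon+(1+|v|^2)^{-k}\big)^{-1}$ with $\varepsilon\in(0,1)$. For $|x|\le|v|+|w|$ we have $|\nabla^2\psi(x)|\le C_k(\psi+\psi_*)$. By \eqref{e:weak}, \eqref{e:taylor}, \eqref{e:kernel} and \eqref{e:L3},
\[ \frac{\mathrm d}{\mathrm dt}\int f\psi\le C_k\iint ff_*\,\psi\,(1+r^{-1})\le C_k\int f\psi .\]
We apply Gr\"onwall's lemma and let $\varepsilon\to0$. This bounds the moment of order $2k$. We conclude with $\int_Ef^2\le\|f\|_3^{3/2}(\int_Ef)^{1/2}$.
\end{proof}

\subsection{Coercivity estimate}

Let $\mathcal E(u)=\iiint A\,f_*(u'-u)^2$.

\begin{lem}[A truncated Nash inequality]\label{l:nash}
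If $0\le u\le f$ and $1\le\Xi\le\sqrt\lambda$, then
\[ \|u\|_2^2\le C\Big(\Xi^3\|u\|_1^2+\Xi^{-7/4}\big(\mathcal E(u)+\|u\|_2^2\big)+\Xi^{-4}\Big).\]
\end{lem}
\begin{proof}
By Lemma~\ref{l:tails} and \eqref{e:L3}, there are $R_0$ and $\delta\in(0,1)$ such that $f$ has mass at most $\frac14$ in $\{|v|>R_0\}$ and in any ball of radius $4\delta$. Let $R\ge1$ and $|v_0|\le R$. Set $g=f\un_{|v|\le R_0}\un_{|v-v_0|\ge4\delta}$, which has mass at least $\frac12$. Let $0\le\eta\le1$ be $\delta^{-1}$-Lipschitz, equal to $1$ for $|v-v_0|\le\delta$ and to $0$ for $|v-v_0|\ge2\delta$. We write
\[ (\eta u)'-\eta u=\eta'(u'-u)+u(\eta'-\eta).\]
Recall that $|v'-w|=r\cos(\theta/2)$. If $g_*\eta'\ne0$, then $2\delta\le r\le CR$, so $A(1,\theta)\le CR^3A(r,\theta)$. If $g_*(\eta'-\eta)\ne0$, then $r\le CR$, so $|\eta'-\eta|\le CR\theta$. Theorem~\ref{t:advw} with $A_0=A(1,\cdot)$ and \eqref{e:kernel} give
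\[ \int\min(|\xi|^2,\lambda)\,|\widehat{\eta u}|^2\dd\xi\le CR^3\big(\mathcal E(u)+\|u\|_2^2\big).\]
Splitting frequencies at $|\xi|=\Xi$, we get
\[ \|\eta u\|_2^2\le C\Xi^3\|\eta u\|_1^2+C\Xi^{-2}R^3\big(\mathcal E(u)+\|u\|_2^2\big).\]
We sum over $O(R^3)$ centres $v_0$, chosen so that the balls of radius $\delta$ cover $\{|v|\le R\}$ and their doubles have bounded overlap. We then take $R=\Xi^{1/24}$ and use Lemma~\ref{l:tails} with $k=96$ for $|v|>R$.
\end{proof}

\subsection{Proof of the uniform bound}

\begin{proof}[Proof of Theorem~\ref{t:unif}]
Let $W=1+\|S_A*f\|_{L^\infty((0,T)\times\R^3)}$. It is finite by \eqref{e:source} with $\ell=0$.

\paragraph{Reduction to a bound on $W$.}
Let $\ell(t)=e^{Wt}\|\fin\|_\infty$. Lemma~\ref{l:breg} with $\varphi=(\cdot-\ell)_+$ gives
\[ \frac{\mathrm d}{\mathrm dt}\int(f-\ell)_+\le\int_{\{f>\ell\}}\big(\ell\,S_A*f-\dot\ell\big)\le0 .\]
So $f\le e^{WT}\|\fin\|_\infty$, and it suffices to bound $W$ independently of $\lambda$.

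\paragraph{Estimate of one truncation.}
Let $\ell\ge\|\fin\|_\infty$ be constant and $u=(f-\ell)_+$. Since $f$ is bounded, Lemma~\ref{l:breg} applies to $\varphi=(\cdot-\ell)_+^2$, for which $d_\varphi(f,f')\ge(u'-u)^2$. Hence
\[ \frac{\mathrm d}{\mathrm dt}\|u\|_2^2+\mathcal E(u)\le W\big(\|u\|_2^2+2\ell\|u\|_1\big),\qquad u(0)=0 .\]
Assume that $\Xi\le\sqrt\lambda$ and that $\Xi^{7/4}/W$ is larger than a suitable constant. We bound $\mathcal E(u)$ from below by Lemma~\ref{l:nash} and obtain
\begin{equation}\label{e:step}
\sup_t\|u\|_2^2\le C\sup_t\Big(\Xi^3\|u\|_1^2+\Xi^{-4}+\ell\,W\,\Xi^{-7/4}\|u\|_1\Big).
\end{equation}

\paragraph{Iteration.}
Let $M=M_0W^{4/5}$, where the constant $M_0\ge1+\|\fin\|_\infty$ will be large. Define
\[ \ell_k=(2-2^{-k})M,\qquad\Xi_k=4^kM^{3/4},\qquad U_k=\sup_t\|(f-\ell_k)_+\|_2^2 .\]
Since $W\le M^{5/4}$, we have $2^kW\Xi_k^{-7/4}\le M^{-1/16}$. Let $k_*$ be the first index with $\Xi_{k_*}>\sqrt\lambda$, and let $C_0\ge1$ be a uniform bound for $\|f\|_3^3$. We claim that
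\begin{equation}\label{e:claim}
U_k\le C_0M^2\,\Xi_k^{-4}\qquad\text{for }0\le k\le k_* .
\end{equation}
For $k=0$ this is $\int_{\{f>M\}}f^2\le C_0/M$. Assume it for some $k<k_*$. By Chebyshev's inequality, $\|(f-\ell_{k+1})_+\|_1\le2^{k+1}U_k/M$. Then \eqref{e:step} with $\ell=\ell_{k+1}$ and $\Xi=\Xi_k$ gives
\begin{align*}
U_{k+1}&\le C\big(4^k\Xi_k^3M^{-2}U_k^2+\Xi_k^{-4}+M^{-1/16}U_k\big)\\
&\le C\big(C_0M^{-3/4}+M^{-2}+M^{-1/16}\big)\,C_0M^2\,\Xi_k^{-4}.
\end{align*}
For $M_0$ large, the factor in front of $C_0M^2\Xi_k^{-4}$ is at most $4^{-4}$. This proves \eqref{e:claim}.

\paragraph{Conclusion.}
We have $U_{k_*}\le C_0M^2\lambda^{-2}$ and $\ell_{k_*}\le2M$. Inserting these bounds in \eqref{e:source} gives $W\le CM=CM_0W^{4/5}$. Hence $W\le(CM_0)^5$.
\end{proof}

\appendix

\section{Construction of strong solutions}\label{s:construction}

\begin{proof}[Proof of Theorem~\ref{t:main}(ii)]
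Here $K_\phi<\infty$. By \eqref{e:moments} and Theorem~\ref{t:scat}, we have $\kappa_B\le4K_\phi$. The same bound holds for the kernels $A_j$ of \eqref{e:Bj}.

\paragraph{Stability.}
Let $f,g\ge0$ be bounded in $W^{1,1}$ and solve \eqref{e:boltz} up to source terms $e_f,e_g\in L^\infty_tL^1_v$. We write
\[ Q_B(f,f)-Q_B(g,g)=Q_B(g,f-g)+Q_B(f-g,f).\]
We apply Lemma~\ref{l:breg} with $\varphi=|\cdot|$ to the first term and Lemma~\ref{l:L1} to the second. This gives
\begin{equation}\label{e:stab}
\frac{\mathrm d}{\mathrm dt}\|f-g\|_1\le CK_\phi\|\nabla f\|_1\|f-g\|_1+\|e_f-e_g\|_1 .
\end{equation}
In particular, strong solutions are unique.

\paragraph{Existence.}
Let $f_j$ be the solution given by Lemma~\ref{l:cutoff} for $A_j$. It satisfies $\|\nabla f_j\|_1^2\le I(f_j)\le I(\fin)$, and it solves \eqref{e:boltz} with the source term $e_j=Q_{A_j-B}(f_j,f_j)$. Hardy's inequality gives $\int f_j\,r^{-2}\dd v\le I(f_j)$. By Lemma~\ref{l:L1} and the Cauchy--Schwarz inequality,
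\[ \|e_j\|_1^2\le CI(\fin)\iint\kappa_{A_j-B}^2(r)\,f_j(v)f_j(w)\dd v\dd w .\]
The functions $\kappa_{A_j-B}$ are uniformly bounded and tend to zero locally uniformly on $(0,\infty)$. The integrals $\iint(r^2+r^{-2})f_j(v)f_j(w)$ are uniformly bounded as well. Hence $\sup_t\|e_j\|_1\to0$.

By \eqref{e:stab}, $f_j$ converges in $C([0,T];L^1)$ for every $T$. The limit $f$ has unit mass and bounded energy, and $I(f(t))\le I(\fin)$ by lower semi-continuity. In particular it is bounded in $W^{1,1}$. The right-hand side of \eqref{e:weak} is at most $K_\phi\|\nabla\psi\|_\infty\|g\|_1\|f\|_1$ in absolute value, so we can pass to the limit in the sense of distributions. Since $Q_B(f,f)\in L^\infty_tL^1_v$, the function $f$ is a strong solution.

\paragraph{Monotonicity.}
For any $s\ge0$, the function $f(s)$ satisfies \eqref{e:data}. By uniqueness, $f(s+\cdot)$ is the solution just constructed from this datum. Therefore $I(f(t))\le I(f(s))$ for all $t\ge s$.
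\end{proof}

\end{document}
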